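# Irreducible characters of affine $\mathfrak{gl}(m|n)$ and of quantum toroidal $\mathfrak{gl}_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the composition multiplicities of Verma modules over the affine Lie superalgebra $\widehat{\mathfrak{gl}}(m|n)$, for every highest weight and every level, are decomposition numbers of cyclotomic rational Cherednik algebras. This determines all irreducible highest weight characters in terms of affine Kazhdan–Lusztig polynomials, whenever the shifted level is neither zero nor the reciprocal of an integer. We also give a Kazhdan–Lusztig formula for every irreducible quasifinite lowest weight module over generic quantum toroidal $\mathfrak{gl}_1$, and prove the deformation conjecture of Feigin, Jimbo, Miwa and Mukhin.

## 1. Results

### 1.1. Background

Feigin, Jimbo, Miwa and Mukhin [FJMM] constructed modules over the quantum toroidal $\mathfrak{gl}_1$ algebra $\mathcal E$ from plane partitions. They asked for the characters of the irreducible modules that appear at resonance, and conjectured that all irreducible lowest weight $\mathfrak{gl}_\infty$-modules with stabilizing weights deform to $\mathcal E$. They also predicted that the resonances are governed by $\widehat{\mathfrak{gl}}(m|n)$, through its $W$-algebra. We treat the character problem for both $\mathcal E$ and $\widehat{\mathfrak{gl}}(m|n)$.

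For affine Lie algebras, the non-critical irreducible characters are known by Kashiwara–Tanisaki [KT]. For finite-dimensional $\mathfrak{gl}(m|n)$ they are given by Brundan's conjecture, proved in [CLW] and [BLW]. For affine superalgebras, formulas are known for special families, notably integrable, relatively integrable and admissible ones; see [KW], [GK]. The super duality of [CKW] treats Dynkin diagrams with a type A tail, which a cyclic diagram lacks. To my knowledge, no formula was known for general highest weights of $\widehat{\mathfrak{gl}}(m|n)$.

For $\mathcal E$, Bershtein–Feigin–Merzon [BFM] computed the characters of the modules given by plane partitions with a pit. Neguț [N] expressed general $q$-character coefficients as dimensions of quotients of a shuffle algebra. Theorem 3 evaluates these dimensions.

### 1.2. The main theorem

Let $\ell=m+n$, and let $V=\mathbb C^{m|n}$ have a homogeneous basis $v_1,\dots,v_\ell$, with the parities $|i|$ in any order. Put $\sigma_i=(-1)^{|i|}$. Extend $v_i$, $|i|$, $\sigma_i$ and the matrix units $e_{ij}$ periodically to all integer indices. **The symbol $\delta_{ij}$ equals $1$ if $i\equiv j \pmod \ell$, and $0$ otherwise.**

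Let $\mathfrak g$ be the affinization of $\mathfrak{gl}(V)$, with its derivation, in which the central term of $[Xt^a,Yt^{-a}]$ acts as
$$a\,\bigl(k\operatorname{str}XY+\operatorname{str}X\operatorname{str}Y\bigr).$$
The shifted level is $\kappa=k+m-n$.

For $\kappa\ne0$ this normalization loses nothing. If $m\neq n$, the irreducible highest weight modules are those of $\widehat{\mathfrak{sl}}(m|n)$ at level $k$, tensored with a Heisenberg Fock space. If $m=n$, the automorphism $X\mapsto X+\frac{1}{2k}\operatorname{str}(X)I$ identifies our form with $k\operatorname{str}XY$.

Put $\nu(i)=\lfloor (i-1)/\ell\rfloor$ and $E_{ij}=e_{ij}t^{\nu(j)-\nu(i)}$. The $E_{ij}$ with $i>j$ span $\mathfrak n^-$, and $E_{j+1,j}$ has weight $-\alpha_j$, for $j\in\mathbb Z/\ell$. Let $M(\Lambda)$ be a Verma module, $L(\Lambda)$ its irreducible quotient, and $\Lambda_j=\Lambda(E_{jj})$. For $\beta=\sum\beta_j\alpha_j$ with $\beta_j\in\mathbb Z_{\ge0}$, vectors of weight $\Lambda-\beta$ have *degree* $|\beta|=\sum\beta_j$.

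Choose positive integers $N_1,\dots,N_\ell$ with sum $N$, and put
$$w_j=\sigma_j(\Lambda_j-N_j)-(\sigma_1+\dots+\sigma_{j-1})\quad(1\le j\le\ell),\qquad w_{j+\ell}=w_j-\kappa .$$
Let $W=S_N\ltimes(\mathbb Z/\ell)^N$. Call the characters of $\mathbb Z/\ell$ *colours*, and let $1^{(a)}_j$ be the idempotent of colour $j$ in the $a$-th factor.

The cyclotomic rational Cherednik algebra $H$ is generated by $W$, commuting elements $x_1,\dots,x_N$, and commuting elements $y_1,\dots,y_N$. The group $S_N$ permutes indices, $x_a$ raises the $a$-th colour by one, and $y_a$ lowers it by one. The remaining relations are
$$
\begin{aligned}
[y_a,x_a]&=\sum_{j=1}^{\ell}(w_j-w_{j+1})1_j^{(a)}+\sum_{b\ne a}(ab)\sum_{j=1}^\ell 1_j^{(a)}1_j^{(b)},\\
[y_a,x_b]&=-(ab)\sum_{j=1}^{\ell}1_{j+1}^{(a)}1_j^{(b)}\qquad(a\ne b).
\end{aligned}\tag{1}
$$
By the PBW theorem [EG], $H=\mathbb C[x]\otimes\mathbb CW\otimes\mathbb C[y]$.

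An $\ell$-multipartition $\mu$ of $N$ labels an irreducible $W$-module $S^\mu$. The component $\mu^{(j)}$ has colour $j$, and a single row corresponds to the trivial representation of a symmetric group. Grade the standard module $\Delta(\mu)=\mathbb C[x]\otimes S^\mu$ by polynomial degree. Let $L(\mu)$ be its graded irreducible quotient, and let $\langle r\rangle$ raise degrees by $r$.

Define a multipartition $\lambda_\beta$ as follows. Its $j$-th component has $N_j-\beta_j+\beta_{j-1}$ boxes. It is **one row if $v_j$ is even, and one column if $v_j$ is odd**.

**Theorem 1.** *Fix any $k\in\mathbb C$, any highest weight $\Lambda$, and $d\ge0$. If all $N_j$ are sufficiently large, then for every $\beta$ with $|\beta|\le d$:*

(a) $\ \dim L(\Lambda)_{\Lambda-\beta}=\dim\operatorname{Hom}_W\bigl(S^{\lambda_\beta},L(\lambda_0)_{|\beta|}\bigr)$;

(b) $\ [M(\Lambda):L(\Lambda-\beta)]=[\Delta(\lambda_0):L(\lambda_\beta)\langle|\beta|\rangle]$.

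The proof gives an effective bound on the $N_j$.

### 1.3. The Kazhdan–Lusztig formula

The Euler element
$$\sum_a x_ay_a+\sum_{a<b}(ab)\sum_j1_j^{(a)}1_j^{(b)}+\sum_{a,j}(w_j+j\kappa/\ell)1_j^{(a)}$$
acts in degree $r$ of $\Delta(\mu)$ by $c(\mu)+r\kappa/\ell$, where
$$c(\mu)=\sum_j\sum_{\square\in\mu^{(j)}}\bigl(\operatorname{content}(\square)+w_j+j\kappa/\ell\bigr).$$
So for $\kappa\ne0$, each $L(\mu)$ occurs in $\Delta(\lambda)$ with at most one shift.

Reversing all parities and the sign of $k$ preserves $\mathfrak g$ and changes the sign of $\kappa$. At non-critical level we may therefore assume $\kappa\notin\mathbb Q_{\ge0}$. The ungraded numbers $[\Delta(\lambda):L(\mu)]$ are given by the following two known results, stated in our labelling.

**(I) Integral parameters** ([RSVV, Theorem 6.9], [L]). Let $\kappa=-e$ with $e\ge2$ an integer, and let all $w_j\in\mathbb Z$. Put $s_j=w_j+C$ for a large integer $C$, and $s=s_1+\dots+s_\ell$. Let $\hat\mu$ be the weight of $\widehat{\mathfrak{gl}}_s$ of level $-e-s$ whose $\rho$-shifted coordinates are
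$$s_j+\mu^{(j)}_i-i+1\qquad(1\le j\le\ell,\ 1\le i\le s_j),$$
listed block by block. Normalize its value on the derivation so that the Casimir eigenvalue is independent of $\mu$. Then
$$[\Delta(\lambda):L(\mu)]=[M_{\mathfrak p}(\hat\lambda):L(\hat\mu)],$$
where $M_{\mathfrak p}$ is the parabolic Verma module for the Levi subalgebra $\bigoplus_j\mathfrak{gl}_{s_j}$. This number is a coefficient of Uglov's canonical basis evaluated at $1$, that is, the value at $1$ of a parabolic affine Kazhdan–Lusztig polynomial [VV, §8].

**(II) Reduction to integral parameters** ([W], the comparison theorem and the passage to Uglov weightings). Let $\kappa\notin\mathbb Q_{\geq 0}$ and $1/\kappa\notin\mathbb Z$. Group the components by the class of $w_j$ modulo $\mathbb Z+\kappa\mathbb Z$. The decomposition number vanishes unless $\lambda$ and $\mu$ have equally many boxes in each group, and it is then a product over the groups.

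For the group containing $i$, list in increasing order the integers $j$ with $w_j-w_i\in\mathbb Z$. Take all of them if $\kappa\notin\mathbb Q$, and those in $[1,a\ell]$ if $\kappa=-e/a$ in lowest terms. The corresponding factor is the number in (I) for the components $j \bmod \ell$, in this order, with parameters $w_j-w_i$. If $\kappa\notin\mathbb Q$, take $e$ sufficiently large.

Together with Theorem 1, these give the following.

**Corollary 2.** *Suppose $\kappa\ne0$ and $1/\kappa\notin\mathbb Z$. Let $\Lambda$ and $\beta$ be arbitrary, and take all $N_j$ large. Then $[M(\Lambda):L(\Lambda-\beta)]$ vanishes unless $c(\lambda_\beta)-c(\lambda_0)=\kappa|\beta|/\ell$. In that case it is the product of parabolic Kazhdan–Lusztig polynomials at $1$ attached to $(\lambda_0,\lambda_\beta)$ by (I) and (II). In particular, if $\kappa=-e$ and all $\Lambda_j\in\mathbb Z$, it equals*
$$[M_{\mathfrak p}(\hat\lambda_0):L(\hat\lambda_\beta)]_{\widehat{\mathfrak{gl}}_s}.$$

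The matrix of these multiplicities is unitriangular, so it determines every $\operatorname{ch}L(\Lambda)$. Theorem 1 also holds when $\kappa=0$ or $1/\kappa\in\mathbb Z$. I do not claim a Kazhdan–Lusztig formula at those levels, because (I) assumes $e\geq2$.

### 1.4. Quantum toroidal $\mathfrak{gl}_1$

We use the conventions of [FJMM], with $C=1$, $q_1q_2q_3=1$, and no $q_i$ a root of unity. By Miki's theorem [FJMM, Theorem 2.1], the irreducible quasifinite lowest weight modules $L(\psi)$ are labelled by rational functions $\psi$ that are regular and nonzero at $0$ and $\infty$. Put
$$\varphi(z,x)=\prod_{i=1}^3\frac{z-q_i^{-1}x}{z-q_ix},\qquad Y_x=\frac{z-q_1x}{z-x}.$$
For a finite multiset $\gamma$ in $\mathbb C^\times$, put $\varphi_\gamma=\prod_{x\in\gamma}\varphi(z,x)$. This function determines $\gamma$. Let $L(\psi)_\gamma$ be the generalized eigenspace of $\psi^\pm(z)$ with eigenvalue $\psi\varphi_\gamma$.

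Suppose first that the parameters are generic, meaning that $\Gamma=\langle q_2,q_3\rangle\cong\mathbb Z^2$. By Lemma 9 below, $\dim L(\psi)_\gamma$ factors over the cosets of $\Gamma$. After rescaling $z$, it suffices to treat $\gamma\subset\Gamma$.

For integers $a_1\le\dots\le a_r$, $b_1\le\dots\le b_r$ and $\tau\in S_r$, put
$$x_l^\tau=q_2^{a_l}q_3^{b_{\tau(l)}},\qquad \psi_\tau=\prod_lY_{x^\tau_l}.$$
Let $\tau_0$ be the longest element of $S_r$, and let $P$ denote the Kazhdan–Lusztig polynomials of $S_r$.

**Theorem 3.** *Let the parameters be generic. For every $\psi$ and every $\gamma\subset\Gamma$, one can choose $r$, $(a_l)$, $(b_l)$ and $\pi\in S_r$ so that $\psi_\pi$ and $\psi$ have the same order at each point of $\gamma$. Make any such choice, with $\pi$ the longest permutation giving that $\psi_\pi$. Then*
$$\dim L(\psi)_\gamma=\sum_{\tau\ge\pi}\operatorname{sgn}(\pi\tau)\,P_{\tau_0\tau,\tau_0\pi}(1)\;n_\tau ,$$
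*where $n_\tau$ counts the $r$-tuples of partitions $(\mu^1,\dots,\mu^r)$ with*
$$\psi_\tau\prod_l\prod_{(i,j)\in\mu^l}\varphi\bigl(z,x_l^\tau q_2^{i-1}q_3^{j-1}\bigr)=\psi_\pi\varphi_\gamma .$$

The next theorem is the conjecture in the introduction of [FJMM]. Let $\theta=(\theta_i)_{i\in\mathbb Z}$ be a complex sequence that is constant for $i\ll0$ and for $i\gg0$. Let $W_\theta$ be the irreducible $\mathfrak{gl}_\infty$-module with lowest weight $\theta$, in the principal grading. Fix $u\ne0$ and $q\in\mathbb C^\times$ not a root of unity. The classical limit of $\mathcal E$ acts on $W_\theta$ by
$$\bar e_l=\frac1{1-q}\sum_i(uq^{-i})^lE_{i,i+1},\qquad \bar f_l=\frac{-1}{1-q^{-1}}\sum_i(uq^{-i})^lE_{i+1,i},$$
where the $E_{ij}$ are now the matrix units of $\mathfrak{gl}_\infty$.

**Theorem 4.** *Every $W_\theta$ deforms to $\mathcal E$. More precisely, put*
$$(q_1,q_2,q_3)=(e^{\hbar},q,q^{-1}e^{-\hbar}),\qquad \psi_\theta=\prod_{i\in\mathbb Z}\frac{z-uq_3^iq_1^{-\theta_i}}{z-uq_3^iq_1^{-\theta_{i+1}}}.$$
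*In each degree, $L(\psi_\theta)$ has the same dimension as $W_\theta$ for all small real $\hbar\ne0$. In suitable bases, the matrices of $e_l,f_l$ are holomorphic at $\hbar=0$ and specialize to those of $\bar e_l,\bar f_l$. Their Taylor series give a flat deformation over $\mathbb C[[\hbar]]$.*

### 1.5. Sources of the methods

To prove Theorem 1, we identify a Dunkl operator with a truncation of the matrix of affine currents. For $\ell=1$ this is the Dunkl operator at infinity of [NS] and [SV]. The functor $F$ below is a Schur–Weyl functor of the kind used for affine Yangians in [G], and the evaluation homomorphism of [G] suggested the comparison.

Theorems 3 and 4 are proved independently of Theorem 1. Their proofs use residue pairings as in [N] and long strings as in [HJ]. Lemma 9 is close in spirit to the covering theorem of [NW].

## 2. Dunkl operators with one marked particle

Let $X$ be an $H$-module, regarded as purely even. Let $W$ act on $V^{\otimes N}$ by permutations with the Koszul sign rule, giving $v_j$ the colour $-j$. Let $W'\subset W$ be the subgroup belonging to the indices $2,\dots,N$. Define exact functors
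$$F(X)=(V^{\otimes N}\otimes X)^W,\qquad \mathcal M_j(X)=\bigl(V^{\otimes(N-1)}\otimes1_j^{(1)}X\bigr)^{W'}.$$
Invariance implies that $e_{jj}^{(b)}=1_j^{(b)}$ on these spaces, for $b\ge2$.

We use the following operators.

- $x=x_1:\mathcal M_j\to\mathcal M_{j+1}$ and $y=y_1:\mathcal M_j\to\mathcal M_{j-1}$.
- $A_j:F\to\mathcal M_j$ is defined by $\xi=\sum_{j=1}^\ell v_j\otimes A_j\xi$.
- $B_j:\mathcal M_j\to F$ sends $\eta$ to the sum of the images of $v_j\otimes\eta$ under the diagonal action of $1,(12),\dots,(1N)$.
- For $p>q$, $E_{pq}=\sum_ae_{pq}^{(a)}x_a^{p-q}$. The sum is over all $a$ on $F$, and over $a\ge2$ on $\mathcal M_j$.

The last formula defines actions of $\mathfrak n^-$. Directly from the definitions, with supercommutators,
$$[x,E_{pq}]=0,\qquad [A_j,E_{pq}]=\delta_{jp}x^{p-q}A_q,\qquad B_px^{p-q}A_q=E_{pq},\qquad B_jA_j=\sum_ae_{jj}^{(a)}.\tag{2}$$

Extend $N_j$ and $\Lambda_j$ periodically, and put
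$$u_j=\sigma_j(\Lambda_j-N_j)-k\nu(j).$$
Then $w_j-w_{j+1}=u_j-u_{j+1}+\sigma_j$ for all $j$. For $j=\ell$ this uses $\kappa=k+m-n$.

**Lemma 5.** *Let $r=p-q>0$. On $\mathcal M_j$ we have*
$$yx-xy=u_j-u_{j+1}+\sigma_jA_jB_j,\tag{3}$$
$$[y,E_{pq}]=\delta_{pq}\,\sigma_p\frac r\ell\,x^{r-1}-(-1)^{|p||q|}\sum_{\substack{j\le h<j+r\\ h\equiv p}}x^{r-1-(h-j)}A_{h-r}B_h\,x^{h-j}.\tag{4}$$

*Proof.* The flip of the tensor factors $1$ and $b$ is $\sum_{i,j=1}^\ell\sigma_je_{ij}^{(1)}e_{ji}^{(b)}$. It sends $v_p\otimes\eta$ to $\sum_{i=1}^\ell(-1)^{|i||p|}v_i\otimes e^{(b)}_{pi}\eta$. Hence, for any $p$ and $q$,
$$A_qB_p=\delta_{pq}+(-1)^{|p||q|}\sum_{b\ge2}e_{pq}^{(b)}(1b)\quad\text{on }\mathcal M_p,\tag{5}$$
where $(1b)$ acts on $X$ only.

By (1), on $\mathcal M_j$ we have $[y,x]=w_j-w_{j+1}+\sum_{b\ge2}e_{jj}^{(b)}(1b)$. Now (5) gives (3).

For (4), expand
$$[y,E_{pq}]=\sum_{b\ge2}\sum_{i=0}^{r-1}e_{pq}^{(b)}\,x_b^{r-1-i}[y_1,x_b]\,x_b^i .$$
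The operator $e^{(b)}_{pq}$ kills all components except those whose $b$-th colour is initially $q$. By (1), the term indexed by $i$ therefore survives only when $j\equiv q+i+1$. It then equals $-e^{(b)}_{pq}x_1^i(1b)x_1^{r-1-i}$.

Put $h=j+r-1-i$ and apply (5). If $p\equiv q$, there are exactly $r/\ell$ values of $h$, which gives the first term of (4). ∎

## 3. The same relations from affine currents

Let $M=M(\Lambda)$, with highest weight vector $\xi_0$. Introduce independent symbols $\omega_i$ for $i\in\mathbb Z$, of parity $|i|$. Put
$$\mathcal N_j=\bigoplus_{i\le j}\omega_i\otimes M,\qquad \deg(\omega_i\otimes\xi)=j-i+\deg\xi .$$
Each graded piece is finite-dimensional. For $r=p-q>0$ and $\varepsilon=|p|+|q|$, define
$$E_{pq}(\omega_i\otimes\xi)=(-1)^{\varepsilon|i|}\bigl(\omega_i\otimes E_{pq}\xi-\delta_{ip}\,\omega_{i-r}\otimes\xi\bigr).\tag{6}$$

Define the Lax operator
$$\Omega(\omega_j\otimes\xi)=\sum_{i\in\mathbb Z}\sigma_i\,\omega_i\otimes E_{ij}\xi\;-\;k\nu(j)\,\omega_j\otimes\xi .$$
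The right side is a formal sum whose terms vanish for $i\ll0$. Let $\mathrm{pr}_j$ be the projection that discards the $\omega_i$ with $i>j$.

Let $x:\mathcal N_j\to\mathcal N_{j+1}$ be the inclusion, and put $A_j\xi=\omega_j\otimes\xi$. Define $y:\mathcal N_j\to\mathcal N_{j-1}$ and $B_j:\mathcal N_j\to M$ by
$$\mathrm{pr}_j(\Omega-u_j)=xy+\sigma_jA_jB_j\quad\text{on }\mathcal N_j.\tag{7}$$
In particular,
$$yA_j\xi=\sum_{i<j}\sigma_i\,\omega_i\otimes E_{ij}\xi,\qquad B_j(\omega_i\otimes\xi)=E_{ji}\xi\ \ (i<j),\qquad B_jA_j=E_{jj}-\Lambda_j+N_j.\tag{8}$$
Let $T$ be the shift $\omega_i\otimes\xi\mapsto\omega_{i-1}\otimes\xi$.

**Lemma 6.** *Relations (3) and (4) hold on $\mathcal N_j$, with the first term of (4) read as $\delta_{pq}\sigma_p(r/\ell)T^r$.*

*Proof.* On $\mathcal N_j$ we have $yx=\mathrm{pr}_j(\Omega-u_{j+1})$. Subtracting (7) gives (3).

We next show that
$$[\Omega,E_{pq}]=\delta_{pq}\,\sigma_p\frac r\ell\,T^r.\tag{9}$$
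Let $\Omega_0$ be $\Omega$ without its last term. From (6),
$$[\Omega_0,E_{pq}](\omega_j\otimes\xi)=(-1)^{\varepsilon|j|}\sum_i\sigma_i\,\omega_i\otimes\Bigl([E_{ij},E_{pq}]-\delta_{jp}E_{i,j-r}+(-1)^{\varepsilon(|i|+|j|)}\delta_{iq}E_{i+r,j}\Bigr)\xi .$$
To obtain the last summand, shift $i$ by $r$ and use $\sigma_p(-1)^{\varepsilon|p|}=\sigma_q(-1)^{\varepsilon|q|}=(-1)^{|p||q|}$.

The expression in large parentheses is the central term of $[E_{ij},E_{pq}]$. Put $a=\nu(p)-\nu(q)$. This central term vanishes unless $i=j-r$, and then it equals $a\sigma_i(k\delta_{jp}+\sigma_p\delta_{pq})$. So
$$[\Omega_0,E_{pq}](\omega_j\otimes\xi)=a\bigl((-1)^{\varepsilon|j|}k\,\delta_{jp}+\sigma_p\delta_{pq}\bigr)\,\omega_{j-r}\otimes\xi .$$
The last term of $\Omega$ contributes $-ak(-1)^{\varepsilon|j|}\delta_{jp}\,\omega_{j-r}\otimes\xi$ to the commutator. Since $a=r/\ell$ when $p\equiv q$, this proves (9).

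On $\mathcal N_j$ we have $y=\mathrm{pr}_{j-1}(\Omega-u_j)$, so
$$[y,E_{pq}]=\mathrm{pr}_{j-1}[\Omega,E_{pq}]+[\mathrm{pr}_{j-1},E_{pq}](\Omega-u_j).$$
The first summand is given by (9). The commutator $[\mathrm{pr}_{j-1},E_{pq}]$ kills $\omega_h\otimes\xi$ unless $j\le h<j+r$ and $h\equiv p$. In that case it gives $-(-1)^{\varepsilon|p|}\omega_{h-r}\otimes\xi$.

Finally, for $\eta\in\mathcal N_j$ and $h\ge j$, the coefficient of $\omega_h$ in $(\Omega-u_j)\eta$ is $\sigma_hB_hx^{h-j}\eta$. This gives the sum in (4). ∎

## 4. Proof of Theorem 1

Put $\Delta=\Delta(\lambda_0)$. The joint eigenspace of the operators $\sum_ae_{jj}^{(a)}$ in $V^{\otimes N}$, with eigenvalues $N'_j$, is the dual of $S^\mu$. Here $\mu^{(j)}$ has $N_j'$ boxes, and is a row or a column according to the parity of $v_j$. Consequently,
$$\text{the corresponding eigenspace of }F(X)\text{ is }\operatorname{Hom}_W(S^\mu,X).\tag{10}$$

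In particular, the degree zero part of $F(\Delta)$ is a line $\mathbb C\xi_0'$. Give $\xi_0$ the parity of $\xi_0'$, and let
$$\phi:M\to F(\Delta)$$
be the $\mathfrak n^-$-homomorphism with $\phi(\xi_0)=\xi'_0$. It maps the weight space $\Lambda-\beta$ into the part of degree $|\beta|$ with eigenvalues $N_j-\beta_j+\beta_{j-1}$. This degree and these eigenvalues determine $\beta$.

Define also
$$\phi_j:\mathcal N_j\to\mathcal M_j(\Delta),\qquad \phi_j(\omega_i\otimes\xi)=x^{j-i}A_i\phi(\xi).$$

**Proposition 7.** *The maps $\phi,\phi_j$ intertwine all the operators $x,y,A_j,B_j,E_{pq}$. If all $N_j\ge d$, then $\phi$ is bijective in degrees at most $d$.*

*Proof.* For $x$ and $A_j$ this is the definition. For $E_{pq}$ and $B_j$, compare (2) with (6) and (8).

Put $\Theta_j=y\phi_j-\phi_{j-1}y$. When $\ell$ divides $r$, we have $\phi_{j-1}T^r=x^{r-1}\phi_j$. So the right sides of (3) and (4) are intertwined, and Lemmas 5 and 6 give
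$$\Theta_{j+1}x=x\Theta_j,\qquad\Theta_jE_{pq}=E_{pq}\Theta_j .$$
For degree reasons, $\Theta_i(\omega_i\otimes\xi_0)=0$. The first identity then gives $\Theta_j(\omega_i\otimes\xi_0)=0$ for all $i\le j$. The second identity and (6) give $\Theta_j(\omega_i\otimes\xi)=0$ by induction on $\deg\xi$. Thus $y$ is intertwined.

The module $S^{\lambda_0}$ is induced from a character of $\prod_j S_{N_j}\ltimes(\mathbb Z/\ell)^{N_j}$. Frobenius reciprocity therefore gives the following description of $F(\Delta)$, up to overall parity. Take the free supercommutative algebra on the variables
$$\zeta_{ij}=v_ix^{i-j}\otimes v_j^*\qquad(1\le j\le\ell,\ i\ge j),$$
where $\zeta_{ij}$ has degree $i-j$ and parity $|i|+|j|$. Then $F(\Delta)$ is spanned by the monomials that have $N_j$ factors with second index $j$, for each $j$. We have $\xi_0'=\prod_j\zeta_{jj}^{N_j}$, and $E_{pq}$ acts by the superderivation $\zeta_{ij}\mapsto\delta_{qi}\zeta_{i+p-q,j}$.

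Consider a PBW monomial $\prod E_{ij}^{n_{ij}}$, with $1\le j\le \ell$ and $i>j$, of degree at most $d\le\min N_j$. It sends $\xi_0'$ to a nonzero multiple of the unique monomial with off-diagonal part $\prod\zeta_{ij}^{n_{ij}}$, plus monomials with fewer off-diagonal factors. So in these degrees $\phi$ is triangular with nonzero diagonal. ∎

For $i<j$, define operators on both $M$ and $F(X)$ by
$$D_{ij}=B_i\,y^{j-i}A_j .$$
They lower degree by $j-i$ and are intertwined by $\phi$. On $M$ they preserve every $\mathfrak g$-submodule, since they are built from the action of $\mathfrak g$.

Put $z_j=xy+\sigma_jA_jB_j$. On $\mathcal N_j$ this is $\mathrm{pr}_j\Omega-u_j$, which preserves degree. Consider the condition
$$z_j\text{ is invertible on the part of }\mathcal N_j\text{ of degree at most }d,\text{ for all }j.\tag{$*$}$$
By periodicity, only $1\le j\le\ell$ need be checked. The finite matrix $\mathrm{pr}_j\Omega$ does not depend on $N_1,\dots,N_\ell$, while $u_j=\sigma_j(\Lambda_j-N_j)$. So $(*)$ excludes only finitely many values of each $N_j$.

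From now on, assume $(*)$ and $N_j\ge d$ for all $j$.

**Lemma 8.** *Let $\xi$ be homogeneous of degree at most $d$.*

1. *If $\xi\in M$, and all $D_{ij}\xi$ lie in a submodule $R\subset M$, then $E_{ij}\xi\in R$ for all $i<j$.*
2. *If $\xi\in F(\Delta)$, and all $D_{ij}\xi$ lie in $F(X)$ for a submodule $X\subset\Delta$, then $y_a\xi\in V^{\otimes N}\otimes X$ for all $a$.*

*Proof.* Let $\mathcal S_i$ be $\bigoplus_{h\le i}\omega_h\otimes R$ in the first case, and $\mathcal M_i(X)$ in the second. Fix $j$, and put $\eta_i=y^{j-i}A_j\xi$ for $i<j$. Then
$$z_i\eta_i=x\eta_{i-1}+\sigma_iA_iD_{ij}\xi .$$

By $(*)$, the inverse of $z_i$ in degrees at most $d$ is a polynomial in $z_i$. So $\eta_i$ is obtained by applying a polynomial in $z_i$ to $z_i\eta_i$. This also holds in the second case, because Proposition 7 shows that $\eta_i$ is the image under $\phi_i$ of an element of degree at most $d$.

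Since $z_i$ preserves $\mathcal S_i$, the inclusion $\eta_{i-1}\in\mathcal S_{i-1}$ implies $\eta_i\in\mathcal S_i$. We have $\eta_i=0$ for $i\ll0$, so $yA_j\xi=\eta_{j-1}\in\mathcal S_{j-1}$.

In the first case, (8) finishes the proof. In the second, $y_1\xi=\sum_jv_j\otimes yA_j\xi$ lies in $V^{\otimes N}\otimes X$. The $S_N$-invariance of $\xi$ gives the same for every $y_a$. ∎

*Proof of (a).* Let $R\subset M$ and $X\subset\Delta$ be the maximal proper graded submodules. Neither irreducible quotient has a nonzero singular vector of positive degree. So for homogeneous $\xi\in M$ with $0<\deg\xi\le d$, Lemma 8 gives
$$\xi\in R\iff\text{all }D_{ij}\xi\in R,\qquad\quad \phi(\xi)\in F(X)\iff\text{all }\phi(D_{ij}\xi)\in F(X).$$
Both $R$ and $F(X)$ vanish in degree zero. By induction on the degree, $\phi$ identifies $R$ with $F(X)$ in degrees at most $d$. Hence it identifies $L(\Lambda)$ with $F(L(\lambda_0))$ in those degrees. Now apply (10).

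*Proof of (b).* Choose a finite graded filtration of $\Delta$ in which each subquotient is either irreducible or zero in degrees at most $d$. Let $X_1/X_2=L(\mu)\langle r\rangle$ be a subquotient whose image under $F$ is nonzero in some degree at most $d$.

Choose $\xi\in F(X_1)\setminus F(X_2)$ of least degree, and a joint eigenvector of the $B_jA_j$. All $D_{ij}\xi$ lie in $F(X_2)$. By Lemma 8, every $y_a$ kills the image of $\xi$ in $V^{\otimes N}\otimes X_1/X_2$. That image therefore lies in the lowest degree part $(V^{\otimes N}\otimes S^\mu)^W$.

By Proposition 7, $\xi$ comes from a weight space $\Lambda-\beta$ of $M$. Hence $r=|\beta|$, and $\mu=\lambda_\beta$ by (10). So only the factors $L(\lambda_\beta)\langle|\beta|\rangle$ contribute to $F(\Delta)$ in degrees at most $d$.

Replacing $\Lambda$ by $\Lambda-\beta$ and $N_j$ by $N_j-\beta_j+\beta_{j-1}$ changes neither $N$ nor the $w_j$. It therefore leaves $H$ unchanged. Take the $N_j$ so large that (a) applies to each of these finitely many weights, for $|\beta|\le d$. Exactness of $F$ then gives, in degrees at most $d$,
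$$\operatorname{ch}M(\Lambda)=\sum_\beta\,[\Delta(\lambda_0):L(\lambda_\beta)\langle|\beta|\rangle]\;\operatorname{ch}L(\Lambda-\beta).$$
Irreducible characters are unitriangular with respect to weights, so these coefficients are the composition multiplicities of $M(\Lambda)$. ∎

## 5. Weight multiplicities are local

We now turn to $\mathcal E$ and compare it with Yangians of finite type A. Each algebra comes with a curve $C$, a function $\varphi$ on $C\times C$, and arrows between points of $C$. It also has a Cartan current $\boldsymbol\psi$, and operators $e[P],f[P]$ depending linearly on a regular function $P$ on $C$.

**For $\mathcal E$.** Take $C=\mathbb C^\times$, $e[z^l]=e_l$ and $f[z^l]=f_l$. The function $\varphi$ is that of §1.4, and the arrows are $x\to q_ix$.

**For the Yangian** whose Dynkin nodes form an interval $I\subset\mathbb Z$. Take $C=I\times\mathbb C$. The operators $e,f,\boldsymbol\psi$ are the Drinfeld currents $x^-,x^+,\xi$. With $(a_{ij})$ the Cartan matrix,
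$$\varphi\bigl((i,v),(j,v')\bigr)=\frac{v-v'-a_{ij}/2}{v-v'+a_{ij}/2}.$$
The arrows are the translations by $\mathbf q_1=(0,-1)$, $\mathbf q_2=(-1,\frac12)$ and $\mathbf q_3=(1,\frac12)$.

In both cases the defining relations give
$$\boldsymbol\psi(z)\,e[P]=e[P\varphi(z,\cdot)]\,\boldsymbol\psi(z),\qquad [f[Q],e[P]]=\oint PQ\,\boldsymbol\psi .\tag{11}$$
Series are expanded at the punctures of $C$. Up to a nonzero constant, $\oint$ is the sum of the residues there, against $dz/z$ or $dv$. On rational functions it is therefore a nonzero multiple of the sum of all residues on $C$.

For rational $\psi$, let $L(\psi)$ be the irreducible module generated by a vector $v_0$ that is killed by $f$ and has eigenvalue $\psi$. Define $L(\psi)_\gamma$ as before.

**Lemma 9.** *The module $L(\psi)$ is the direct sum of the spaces $L(\psi)_\gamma$, and the following hold.*

1. *$L(\psi)_\gamma=0$ unless every point of $\gamma$ is reached from a pole of $\psi$ by a path of arrows inside $\gamma$.*
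2. *$\dim L(\psi)_\gamma$ depends only on the directed graph on the support of $\gamma$, with each vertex labelled by its multiplicity and by the order of $\psi$ there. The dependence is the same for both algebras.*
3. *This dimension is multiplicative over the connected components of the graph.*

*Proof.* The degree $d$ part of $L(\psi)$ is the quotient of the space of regular functions on $C^d$ by the kernel of the pairing
$$S(Q,P)\,v_0=f[Q_d]\cdots f[Q_1]\,e[P_d]\cdots e[P_1]\,v_0 ,$$
extended bilinearly from product functions. Repeated use of (11) gives
$$S(Q,P)=\sum_{\tau\in S_d}\oint_{z_d}\!\cdots\!\oint_{z_1}Q(z_1,\dots,z_d)\,P(z_{\tau^{-1}1},\dots,z_{\tau^{-1}d})\prod_a\psi(z_a)\prod_{\substack{a<b\\ \tau a>\tau b}}\varphi(z_a,z_b).\tag{12}$$

Write each iterated integral as a sum over points $(x_1,\dots,x_d)\in C^d$. The variable $z_a$ runs over a small circle around $x_a$, with radii decreasing rapidly in $a$. A point contributes only if each $x_a$ is a pole of $\psi$ or the target of an arrow from some $x_b$ with $b>a$. So only finitely many points contribute.

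Each contribution depends on finite jets of $Q$ and $P$ at orderings of one multiset $\gamma$. Jets at distinct points can be prescribed independently. Hence $S=\bigoplus_\gamma S_\gamma$, where $S_\gamma$ pairs collections of holomorphic germs at the orderings of $\gamma$.

The current $\boldsymbol\psi(z)$ multiplies $P$ by $\psi(z)\prod_a\varphi(z,z_a)$. Therefore $\dim L(\psi)_\gamma=\operatorname{rank}S_\gamma$. This proves the decomposition and assertion 1.

Use the local coordinate $t$ given by $z=xe^t$ for $\mathcal E$, and by translation for the Yangian. Multiplying $\psi$ or the measure by an invertible germ does not change the rank, since the factor can be absorbed into $Q$.

Near $(x,x')$, the function $\varphi$ is an invertible germ times
$$(t-t')^{\#(x\to x')-\#(x'\to x)}.$$
Moreover $\varphi(z,z')\varphi(z',z)=1$ and $\varphi(x,x)=-1$. So for two sets of data with the same labelled graph, the ratio $\chi$ of the two functions $\varphi$ is invertible, with $\chi(z,z')\chi(z',z)=1$ and $\chi(x,x)=1$.

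Order the support of $\gamma$. Near $(x,x')$, let $g$ be $\chi$ if $x<x'$, and $1$ if $x>x'$. If $x=x'$, let $g$ be the square root of $\chi$ that equals $1$ at $(x,x)$. Then $\chi(z,z')=g(z,z')/g(z',z)$, and hence
$$\prod_{\substack{a<b\\ \tau a>\tau b}}\chi(z_a,z_b)=\frac{\prod_{a<b}g(z_a,z_b)}{\prod_{a<b}g(z_{\tau^{-1}a},z_{\tau^{-1}b})}.$$
In (12), the numerator is absorbed into $Q$ and the denominator into $P$. This proves assertion 2.

By the same argument we may replace $\varphi$ by $1$ between different components of the graph. Then $S_\gamma$ is the pullback of the tensor product of the pairings of the components, along the surjections that sum germs over all shuffles. This proves assertion 3. ∎

## 6. Proofs of Theorems 3 and 4

### Proof of Theorem 3

We have
$$Y_xY_{xq_1}\cdots Y_{xq_1^{s-1}}=\frac{z-xq_1^s}{z-x}.$$
Place one end of such a string at a given point of $\gamma$, and take $s$ so large that the other end lies outside $\gamma$. This produces a simple pole or a simple zero at that point, and no other zero or pole on $\gamma$. A product of such strings gives the required $\psi_\pi$.

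By genericity, $q_i\mapsto\mathbf q_i$ defines an embedding $\Gamma\to\mathbb Z\times\mathbb C$ that respects arrows. Take $I$ large. Then $Y_x$ corresponds to the highest weight of a fundamental Yangian module, which has a pole at $x$ and a zero at $x+\mathbf q_1$. By Lemma 9, $\dim L(\psi)_\gamma$ is the multiplicity of $\gamma$ in the finite-dimensional irreducible Yangian module $L_\pi$ corresponding to $\psi_\pi$.

Let $M_\tau$ be the tensor product of the fundamental modules corresponding to the factors of $\psi_\tau$. We use two known facts.

First, the Kazhdan–Lusztig formula for type A Yangians ([AS], [A]) gives, in the Grothendieck group,
$$[L_\pi]=\sum_{\tau\ge\pi}\operatorname{sgn}(\pi\tau)P_{\tau_0\tau,\tau_0\pi}(1)\,[M_\tau].$$
The segments attached to $M_\tau$ are $[a_l,\,b_{\tau(l)}-\min I]$, and $\pi$ is longest in its double coset.

Second, $q$-characters are multiplicative [K]. The fundamental modules are exterior powers, and the one at $x$ has a weight basis indexed by partitions in a rectangle. The box $(i,j)$ contributes the point $x+(i-1)\mathbf q_2+(j-1)\mathbf q_3$. For large $I$, the rectangle imposes no restriction on partitions of size at most $|\gamma|$.

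For both algebras,
$$\varphi(z,x)=\frac{Y_{xq_2}Y_{xq_3}}{Y_xY_{xq_2q_3}}.$$
So a transposition that raises $\tau$ in the Bruhat order multiplies $\psi_\tau$ by the product of $\varphi(z,x)$ over a rectangle of points $x$. For $\tau\ge\pi$ it follows that $\psi_\tau=\psi_\pi\varphi_{\gamma_\tau}$, with the same multiset $\gamma_\tau$ for both algebras. The multiplicity of $\psi_\pi\varphi_\gamma$ in $M_\tau$ is therefore $n_\tau$. ∎

### Proof of Theorem 4

*Dimensions.* Fix $d$. Let $I$ contain all integers within distance $d+1$ of an index $i$ with $\theta_i\ne\theta_{i+1}$. The irreducible Yangian module with highest weight
$$\xi_i(v)=\frac{v-\theta_i-i/2}{v-\theta_{i+1}-i/2}$$
is an evaluation module. It is irreducible over the underlying Lie algebra $\mathfrak{sl}_{|I|+1}$, with highest weight $(\theta_{i+1}-\theta_i)_{i\in I}$. So in degrees at most $d$ it has the same dimensions as $W_\theta$.

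Consider the map
$$\iota(i,v)=uq_3^iq_1^{i/2-v}=uq^{-i}e^{-\hbar(v+i/2)}.$$
It carries translation by $\mathbf q_j$ to multiplication by $q_j$. It carries the zeros and poles of the $\xi_i$ to those of $\psi_\theta$. Since $q$ is not a root of unity, $\iota$ is injective on any given finite set for small $\hbar\ne0$.

Apply this to the points reached from those zeros and poles by at most $d+1$ arrows. Assertions 1 and 2 of Lemma 9 give $\dim L(\psi_\theta)_d=\dim(W_\theta)_d$.

*The limit.* Put $g_0=\prod_i(1-q_i)$, which has a simple zero at $\hbar=0$. Put $K^\pm(z)=(\psi^\pm(z)-1)/g_0$. Then $[e_a,f_b]=H_{a+b}$, where $\sum_lH_lz^{-l}=K^+(z)-K^-(z)$. Also, by (11),
$$K^\pm(z)\,e[P]=e[P\varphi]\,K^\pm(z)+e[P(\varphi-1)/g_0].$$
Both $\varphi$ and $\psi_\theta$ equal $1$ at $\hbar=0$. So all coefficients in these rules are holomorphic there, as are the eigenvalues of $K^\pm$ on $v_0$. Hence the vacuum matrix coefficient of any word in the $e_l,f_l$ is holomorphic at $\hbar=0$.

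With $c=(1-q)(1-q^{-1})$, its value at $\hbar=0$ is computed from $f_lv_0=0$ and
$$[e_a,f_b]=H_{a+b},\qquad [H_l,e_a]=-\frac{(1-q^l)(1-q^{-l})}{c}\,e_{a+l},\qquad H_lv_0=\frac1c\sum_i(\theta_{i+1}-\theta_i)(uq^{-i})^l\,v_0 .$$
The operators $\bar e_l,\bar f_l$ on $W_\theta$ satisfy the same rules. So the limit is the corresponding matrix coefficient in $W_\theta$.

On each graded piece of $W_\theta$, only finitely many $E_{i,i+1}$ and $E_{i+1,i}$ act nontrivially. By the Vandermonde determinant, each acts there as a linear combination of the $\bar e_l$ or of the $\bar f_l$. We can therefore choose $\dim(W_\theta)_d$ words of length $d$ in the $e_l$, and equally many in the $f_l$, whose pairing matrix $G_d(\hbar)$ is invertible at $\hbar=0$.

By the equality of dimensions, these $e$-words give a basis of $L(\psi_\theta)_d$ for small $\hbar\neq0$. In these bases, the matrix of $e_l$ or $f_l$ is $G_{d\pm1}(\hbar)^{-1}$ times a matrix of vacuum coefficients. It is holomorphic at $\hbar=0$, with the required value. The defining relations of $\mathcal E$ pass to the Taylor series by analyticity. ∎
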